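# Exact exponential decay for quasi-periodic operators on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the supercritical almost Mathieu operator with Diophantine parameters, the eigenfunctions and the averaged dynamics decay exactly at the Lyapunov rate. On $\mathbb Z^d$ with $d\ge2$, only upper bounds have been available. We determine the exact rates in every dimension for finite-range operators with cosine potential, including the almost Mathieu operator on $\mathbb Z^d$. The rates are given by a convex body, the set of imaginary phases at which the Lyapunov exponent of the dual cocycle vanishes. Frequency and phase are arbitrary Diophantine parameters, and there is no assumption on the coupling. In particular, the localization length exists, is continuous in the energy, and diverges at the boundary of the localized regime.

## 1. Introduction

Let $V(x)=\sum_k\hat V_ke^{2\pi i\langle k,x\rangle}$ be a real trigonometric polynomial on $\mathbb T^d$ whose Fourier support spans $\mathbb R^d$. We study the operators
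$$(H_\theta u)_n=\sum_{k\in\mathbb Z^d}\hat V_ku_{n-k}+2\cos2\pi(\theta+\langle n,\alpha\rangle)u_n,\qquad n\in\mathbb Z^d,\tag{1.1}$$
together with their Aubry duals
$$(\hat H_x\phi)_j=\phi_{j+1}+\phi_{j-1}+V(x+j\alpha)\phi_j,\qquad j\in\mathbb Z.\tag{1.2}$$
The two families have the same spectrum $\Sigma$. For $V=\lambda^{-1}\sum_l2\cos2\pi x_l$, the operator $\lambda H_\theta=\Delta+2\lambda\cos2\pi(\theta+\langle n,\alpha\rangle)$ is the almost Mathieu operator (AMO) on $\mathbb Z^d$.

Throughout, $\alpha$ is Diophantine: for some $\kappa,\tau>0$ we have $\|\langle k,\alpha\rangle\|_{\mathbb T}\ge\kappa|k|^{-\tau}$ for all $k\ne0$. The set of Diophantine phases is $\Theta=\bigcup_{\gamma,s>0}\Theta(\gamma,s)$, where
$$\Theta(\gamma,s)=\{\theta\in\mathbb T:\ \|2\theta-\langle k,\alpha\rangle\|_{\mathbb T}\ge\gamma(1+|k|)^{-s}\ \text{ for all }k\in\mathbb Z^d\}.$$

Decay rates are well understood when $d=1$. Aubry and André [1] predicted that for $\lambda>1$ the eigenfunctions of the AMO decay at the rate $\ln\lambda$. Jitomirskaya [21] proved localization for Diophantine parameters, and Jitomirskaya and Liu [24] found the full asymptotics of the eigenfunctions. For Lyapunov decay with general analytic potentials, see [29].

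Jitomirskaya, Krüger and Liu [23] proved that the exponential decay rate in expectation of the AMO exists and equals $\ln\lambda$. They suggested that a link between this rate and the Lyapunov exponent should persist in other models. Ge, You and Zhou [17, §1.3] asked whether the existence of an exact rate is a general phenomenon.

For $d\ge2$, localization at large coupling was proved for various quasi-periodic models and parameter sets in [8, 6, 5, 25]. For (1.1) with a fixed Diophantine frequency, Jitomirskaya and Kachkovskiy [22] obtained pure point spectrum for almost every phase. Ge and You [16] obtained Anderson localization for every $\theta\in\Theta$ when the dual cocycles are almost reducible. Multiscale analysis at fixed frequency is developed by Cao, Shi and Zhang [7]. The most precise dynamical result we know is in [17]: the AMO on $\mathbb Z^d$ has decay rate in expectation at least $(1-\varepsilon)\ln\lambda$ if $\lambda>\lambda_0(\alpha,d,\varepsilon)$.

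These higher dimensional results bound the eigenfunctions from above only. The matching lower bounds in dimension one use transfer matrices, which (1.1) does not have when $d\ge2$. To our knowledge, it was open whether the eigenfunctions of the AMO on $\mathbb Z^d$, or its averaged dynamics, have an exact exponential rate at any coupling. We show that they do, and we identify the rates.

Let $L(E,y)$ be the Lyapunov exponent of (1.2) at the energy $E$ and the complex phase $x-\frac i{2\pi}y$, where $y\in\mathbb R^d$. Put
$$K_E=\{y\in\mathbb R^d:L(E,y)=0\},\qquad\Sigma_{\rm loc}=\{E\in\Sigma:\operatorname{int}K_E\ne\emptyset\}.$$
The set $K_E$ is compact, convex and symmetric. For $E\in\Sigma_{\rm loc}$, its support function and radial function are
$$h_E(\xi)=\max_{y\in K_E}\langle\xi,y\rangle,\qquad r_E(\eta)=\max\{t:t\eta\in K_E\}.$$

**Theorem 1.1.** *Let $\theta\in\Theta$, and let $u\ne0$ be an exponentially decaying solution of $H_\theta u=Eu$. Then $E\in\Sigma_{\rm loc}$. For every $\varepsilon>0$,*
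$$|u_n|\le C_\varepsilon e^{-(1-\varepsilon)h_E(n)},\tag{1.3}$$
*and for every $\eta\in\mathbb R^d\setminus\{0\}$,*
$$\lim_{R\to\infty}\frac1R\ln\max_{\langle n,\eta\rangle\ge R}|u_n|=-r_E(\eta).\tag{1.4}$$

Note that (1.4) is a limit, and that it holds for each individual eigenfunction.

**Corollary 1.1.** *Let $u$ be as in Theorem 1.1.*

1. *For every norm $\|\cdot\|$ on $\mathbb R^d$, $\ \lim_{R\to\infty}\frac1R\ln\max_{\|n\|\ge R}|u_n|=-\min_{\|\xi\|=1}h_E(\xi)$.*
2. *Let $\xi$ be an outer normal at a point of $\partial K_E$ with a unique supporting hyperplane. Then there are lattice points $n(R)=R\xi+o(R)$ with $\ln|u_{n(R)}|=-Rh_E(\xi)+o(R)$.*

Thus the localization length is $\ell(E)=1/\min_{|\xi|=1}h_E(\xi)$, the reciprocal of the inradius of $K_E$. We set $\ell(E)=\infty$ on $\Sigma\setminus\Sigma_{\rm loc}$. The next theorem shows that Theorem 1.1 describes the entire spectrum in $\Sigma_{\rm loc}$.

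**Theorem 1.2.** *The set $\Sigma_{\rm loc}$ is relatively open in $\Sigma$, and $K_E$ depends continuously on $E\in\Sigma_{\rm loc}$. The function $\ell:\Sigma\to(0,\infty]$ is continuous. For every $\theta\in\Theta$, the operator $H_\theta$ has Anderson localization on $\Sigma_{\rm loc}$.*

For an open interval $I$ that meets $\Sigma$, put
$$\mathcal C_I(n)=\int_{\mathbb T}\sup_{t\in\mathbb R}|\langle\delta_n,e^{-itH_\theta}\chi_I(H_\theta)\delta_0\rangle|\,d\theta,\qquad K_I=\bigcap_{E\in\Sigma\cap I}K_E .$$
Let $h_I$ and $r_I$ be the support and radial functions of $K_I$.

**Theorem 1.3.** *$\mathcal C_I$ decays exponentially if and only if $K_I$ has nonempty interior. In that case (1.3), (1.4) and Corollary 1.1 hold with $\mathcal C_I,K_I,h_I,r_I$ in place of $u,K_E,h_E,r_E$. In all cases,*
$$\liminf_{|n|\to\infty}\frac{-\ln\mathcal C_I(n)}{|n|}=\inf_{E\in\Sigma\cap I}\frac1{\ell(E)}.\tag{1.5}$$

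**Remark 1.1.** For $I=\mathbb R$, the left side of (1.5) is the rate estimated from below in [17]. By [17] and Theorem 1.3, $\Sigma_{\rm loc}=\Sigma$ if $V=\lambda^{-1}V_0$ with $\lambda$ large. For the supercritical AMO on $\mathbb Z$ we have $K_E=[-\ln\lambda,\ln\lambda]$ on $\Sigma$, and we recover the known rate.

**Remark 1.2.** Rates in $d\geq2$ may depend on the direction. Theorem 1.3 answers the question of [17] for the operators (1.1), with a lattice point replaced by a half-space. We do not claim lower bounds at individual sites, where an eigenfunction may vanish. If $\partial K_E$ has corners, we do not prove Corollary 1.1(2) for the normals at those corners. Formula (1.4) has no such restriction.

**Remark 1.3.** Hatano and Nelson [19] proposed measuring the localization length by an imaginary gauge field, and $y$ is such a field for (1.1). When $d=1$, the half-length of $K_E$ corresponds to Avila's subcritical radius [2], which is related to the Lyapunov exponents of (1.1) in [15].

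The proof has two main ingredients. First, the dual transfer matrices grow at most quasi-polynomially inside $K_E$. This allows us to continue the Fourier transform of an eigenfunction to the whole tube over $\operatorname{int}K_E$, which gives (1.3). Second, suppose that an eigenfunction is too small in a half-space at a single large scale. Its truncation is then an approximate Bloch wave slightly outside $K_E$. There the Lyapunov exponent is positive, so the wave must be exponentially small on half of the torus. This contradicts the convexity of its logarithmic mean, and gives (1.4).

## 2. Preliminaries

### 2.1. Functions on tubes

We write $\mathbb B(y,r)$ for a closed Euclidean ball. Let $\mathbb T_y=\{x-\frac i{2\pi}y:x\in\mathbb T^d\}$, with its Haar probability measure. On $\mathbb T_y$ we have $|e^{2\pi i\langle n,z\rangle}|=e^{\langle n,y\rangle}$. The *tube over* $Y\subset\mathbb R^d$ is $\bigcup_{y\in Y}\mathbb T_y$.

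For a holomorphic function $F$, possibly vector or matrix valued, put $|F|_y=\sup_{\mathbb T_y}\|F\|$. The function $\ln|F|_y$ is convex in $y$. So is $\int_{\mathbb T_y}\ln|F|$ when $F\not\equiv0$ is scalar.

Since $\alpha$ is Diophantine, there is $b\ge1$ such that for $0<\delta\le\frac12$,
$$\{j\alpha:0\le j\le\delta^{-b}\}\ \text{ is $\delta$-dense in }\mathbb T^d.\tag{2.1}$$

**Lemma 2.1.** *Let $S$ be large, depending only on $d$. Suppose that $F$ is holomorphic near the tube over $\mathbb B(y,1/S)$, and that $\|F\|\le e^S|F|_y$ on this tube. Then $\|F\|\le e|F|_y$ and $\|\nabla F\|\le CS^2|F|_y$ over $\mathbb B(y,S^{-2}/2)$. Moreover, for each $z\in\mathbb T_y$ there is $0\le j\le S^{3b}$ with $\|F(z+j\alpha)\|\ge|F|_y/2$.*

*Proof.* Convexity gives $\|F\|\le e|F|_y$ over $\mathbb B(y,S^{-2})$, and Cauchy's estimate bounds the gradient. Hence $\|F\|\ge|F|_y/2$ within distance $S^{-3}$ of a maximum point on $\mathbb T_y$. Now use (2.1). ∎

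### 2.2. The dual cocycle

For $E\in\mathbb R$ let
$$A(z)=\begin{pmatrix}E-V(z)&-1\\1&0\end{pmatrix},\qquad A_n(z)=A(z+(n-1)\alpha)\cdots A(z),\qquad A_{-n}(z)=A_n(z-n\alpha)^{-1}.$$
Put $\Phi_n(y)=\ln|A_n|_y$. This quantity is nonnegative, convex and even in $y$, and subadditive in $n$. Also $\Phi_{-n}=\Phi_n$. By unique ergodicity [14],
$$L(E,y)=\lim_{n\to\infty}\Phi_n(y)/n=\inf_{n\ge1}\Phi_n(y)/n .$$
Thus $L(E,\cdot)$ is convex and even, and it is minimal at $0$.

The cocycle is uniformly hyperbolic on $\mathbb T_y$ if and only if $\inf_{\mathbb T_y}\|A_n\|$ grows exponentially [10]. In that case the unstable direction at $z$ is the limit of the most expanded image directions of $A_n(z-n\alpha)$, and it is holomorphic near $\mathbb T_y$. On $\mathbb T_0$, uniform hyperbolicity is equivalent to $E\notin\Sigma$ [9].

Let $k$ be a vertex of the convex hull of the Fourier support of $V$. The upper left entry of $A_n$ has a Fourier coefficient of modulus $|\hat V_k|^n$ at $nk$. This gives Herman's bound [20],
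$$L(E,y)\ge\ln|\hat V_k|+\langle k,y\rangle.$$
It follows that the set $Z=\{(E,y):L(E,y)=0\}\subset\Sigma\times\mathbb R^d$ is bounded. Fix $C_0\ge1$ such that $\Phi_1\le C_0$ within distance $1$ of $Z$.

### 2.3. The integrated density of states

Let $\mathcal N$ be the integrated density of states, and let $\rho(E)\in[0,\frac12]$ be the fibered rotation number. We use the following standard facts [9, 22].

The function $\rho$ is continuous, $\mathcal N=1-2\rho$, and $d\mathcal N$ has support $\Sigma$. On spectral gaps, $2\rho\in\mathbb Z+\langle\mathbb Z^d,\alpha\rangle$. The rotation number is unchanged by real conjugacies homotopic to a constant. Finally, for continuous $f$,
$$\int_{\mathbb T}\langle\delta_n,f(H_\theta)\delta_n\rangle\,d\theta=\int f\,d\mathcal N.\tag{2.2}$$

Consequently, each $\theta\in\Theta$ determines a unique $E(\theta)\in\Sigma$ with $\rho(E(\theta))=\|\theta\|_{\mathbb T}$. The map $\theta\mapsto E(\theta)$ is continuous on $\Theta$, and it pushes Lebesgue measure forward to $d\mathcal N$. We write $\mathcal R_t$ for the rotation by the angle $2\pi t$.

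### 2.4. Aubry duality

A *Bloch wave of phase $\theta$* is a nonzero analytic map $U:\mathbb T^d\to\mathbb C^2$ with
$$A(z)U(z)=e^{2\pi i\theta}U(z+\alpha).$$
Bloch waves correspond to exponentially decaying solutions of $H_\theta u=Eu$ through
$$\psi(z)=\sum_nu_ne^{2\pi i\langle n,z\rangle},\qquad U(z)=\begin{pmatrix}\psi(z)\\e^{-2\pi i\theta}\psi(z-\alpha)\end{pmatrix}.\tag{2.3}$$
The map $U^*(z)=\overline{U(\bar z)}$ is a Bloch wave of phase $-\theta$. The following lemma is standard; see [27].

**Lemma 2.2.** *Let $U$ be a Bloch wave of phase $\theta\in\Theta$. Then the matrix $\mathcal U=(U,U^*)$ has constant nonzero determinant, and*
$$A_n(z)=\mathcal U(z+n\alpha)\operatorname{diag}(e^{2\pi in\theta},e^{-2\pi in\theta})\,\mathcal U(z)^{-1}.\tag{2.4}$$
*Every Bloch wave with the same phase and energy is a multiple of $U$. If $U$ is holomorphic over an open ball centered at $0$, then this ball lies in $K_E$.*

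*Proof.* The determinant is invariant under translation by $\alpha$, so it is constant. By minimality, $U$ has no real zeros. If the determinant vanished, then $U=fU^*$ on $\mathbb T^d$, with $|f|=1$ and $f(x)=e^{4\pi i\theta}f(x+\alpha)$. For $\theta\in\Theta$ this equation has only the zero solution, a contradiction. Formula (2.4) follows, and it shows that $A_n$ is bounded on each torus over the ball.

If $f_1U+f_2U^*$ has phase $\theta$, then $f_1$ is invariant and $f_2$ solves the same equation as $f$. So $f_1$ is constant and $f_2=0$. ∎

## 3. Growth of the dual cocycle

This section proves two propositions. Its constants are uniform in $(E,y)\in Z$.

**Proposition 3.1.** *The set $Z$ is compact. There is $q\ge2$ such that, for $0<r\le1$,*
$$\mathbb B(y_0,r)\subset K_E\quad\Longrightarrow\quad\Phi_n(y_0)\le C_r\ln^q(|n|+2)\ \text{ for all }n.$$

**Proposition 3.2.** *Let $Y$ be a compact subset of $\operatorname{int}K_{E_0}$. Then $Y\subset K_E$ for all $E\in\Sigma$ sufficiently close to $E_0$.*

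We combine large deviations with an avalanche principle, as in Goldstein and Schlag [18]. Here the deviations are measured against the actual size of $\Phi_m$, rather than against $m$. Fix $\sigma=1/(4b+3)$.

**Lemma 3.1.** *Let $(E,y)\in Z$, let $S$ be large, and suppose that $\Phi_m\le S$ on $\mathbb B(y,S^{-\sigma})$. Then for $1\le N\le\exp(S^\sigma)$,*
$$\Phi_{Nm}(y)\ge(N-1)\big(\Phi_{2m}(y)-\Phi_m(y)-S^{1-\sigma}\big).$$

*Proof.* Put $\delta=S^{-4\sigma}$. We have $0\le\Phi_{2m}\le2S$ on $\mathbb B(y,S^{-\sigma})$. By convexity,
$$\ln\|A_{2m}\|\le\Phi_{2m}(y)+CS^{1-3\sigma}$$
on every complex ball of radius $6\delta$ centered on $\mathbb T_y$.

Let $z_0$ maximize $\|A_{2m}\|$ on $\mathbb T_y$. One translation by $\alpha$ changes $\ln\|A_{2m}\|$ by at most $2C_0$. Hence
$$\ln\|A_{2m}(z_0+j\alpha)\|\ge\Phi_{2m}(y)-CS^{1-3\sigma},\qquad0\le j\le\delta^{-b}=S^{1-3\sigma}.$$
By (2.1), the real $\delta$-balls about these points cover $\mathbb T_y$. At each of the points, apply Lemma 5.1 to the largest entry of $A_{2m}$, with $T=cS^{2\sigma}$. We obtain
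$$\ln\|A_{2m}\|\ge\Phi_{2m}(y)-\tfrac12S^{1-\sigma}$$
outside a subset of $\mathbb T_y$ of measure at most $CS\exp(-cS^{2\sigma})<\exp(-S^\sigma)$.

There is therefore $z\in\mathbb T_y$ such that this bound holds at $z+jm\alpha$ for all $0\le j<N$. Put $a=\Phi_{2m}(y)-\Phi_m(y)-S^{1-\sigma}$. If $a\le0$, there is nothing to prove. If $a>0$, apply Lemma 5.2 to the matrices $A_m(z+jm\alpha)$. ∎

**Lemma 3.2.** *If $(E,y)\in Z$, then $\Phi_n(y)\le Cn^{1-\sigma}$ for all $n\ge1$.*

*Proof.* For $m$ a power of two, put $s_m=(\Phi_{2m}(y)-\Phi_m(y))/m$. Then $|s_m|\le C_0$ and $s_m\to0$. For large $m$, Lemma 3.1 with $S=C_0m$ and $N=m^2$ gives
$$\Phi_{m^3}(y)-\Phi_{m^2}(y)\ge(m^3-m^2)(s_m-C_1m^{-\sigma}).$$
The left side equals $\sum m's_{m'}$, summed over the powers of two $m'\in[m^2,m^3)$. So $s_{m'}\ge s_m-C_1m^{-\sigma}$ for some $m'\ge m^2$.

Put $\tilde s_m=s_m-2C_1m^{-\sigma}$. Once $m^\sigma\ge2$, we get $\tilde s_{m'}\ge\tilde s_m$. Iterating, and using $\tilde s_m\to0$, we find that $\tilde s_m\le0$ for all $m$ above a uniform threshold. Thus $\Phi_{2m}(y)\le\Phi_m(y)+2C_1m^{1-\sigma}$. Summation proves the claim for powers of two. The general case follows from subadditivity and the binary expansion of $n$. ∎

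**Proof of Proposition 3.1.** The bound of Lemma 3.2 passes to limits in $(E,y)$, so $Z$ is closed.

Let $\Lambda_j$ be the maximum of $\Phi_{2^j}$ on $\mathbb B(y_0,r/j)$. For $j\ge j_0(r)$ put
$$m=2^j,\qquad S=\max\{\Lambda_j,j^{3/\sigma}\},\qquad N=\lceil m^{1/\sigma}\rceil\le\exp(S^\sigma).$$
Let $y\in\mathbb B(y_0,r/(j+1))$. Since $S^{-\sigma}\le j^{-3}$, we have $\mathbb B(y,S^{-\sigma})\subset\mathbb B(y_0,r/j)$, so Lemma 3.1 applies. Lemma 3.2 gives $\Phi_{Nm}(y)\le C(Nm)^{1-\sigma}\le CN$. Therefore
$$\Phi_{2m}(y)\le\Phi_m(y)+S^{1-\sigma}+C\le S+2S^{1-\sigma}.$$
It follows that $\Lambda_{j+1}^\sigma\le\max\{\Lambda_j^\sigma,j^3\}+2$, and hence $\Lambda_j^\sigma\le C_rj^3$. The binary expansion of $n$ gives the result with $q=1+3/\sigma$. ∎

For Proposition 3.2 we need a version of Avila's quantization of the acceleration [2]. When $d\ge2$ the unstable bundle can be topologically nontrivial [12], and the slopes of $L$ need not be integers.

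**Lemma 3.3.** *Suppose that the cocycle is uniformly hyperbolic on $\mathbb T_y$, and that its unstable direction $v:\mathbb T_y\to\mathbb{CP}^1$ satisfies $\|\nabla v\|\le G$. Then $L(E,\cdot)$ is differentiable at $y$. Each partial derivative lies in $\mathbb Z+\langle k,\alpha\rangle$ for some $k\in\mathbb Z^d$ with $|k|\le CG^2$.*

*Proof.* Near $y$ we have $L(E,y')=\int_{\mathbb T_{y'}}\ln\mu$, where the smooth function $\mu(z)$ is the norm of $A(z)$ restricted to $v(z)$. Consider $\partial_{y_1}$, and write $z=(z_1,z')$.

For fixed $z'$, the line bundle $v$ has a nowhere vanishing holomorphic section $s$ over an annulus in $z_1$. Put
$$\beta(z')=\partial_{y_1}\int\ln\|s\|\,dx_1=\frac1{2\pi}\operatorname{Im}\int\frac{\langle\partial_{x_1}s,s\rangle}{\|s\|^2}\,dx_1\pmod1 .$$
A change of section adds a winding number, so $\beta$ is well defined. The differential of the form $\operatorname{Im}\langle ds,s\rangle/\|s\|^2$ is a constant multiple of the pullback of the area form of $\mathbb{CP}^1$. By Stokes' theorem, $\beta:\mathbb T^{d-1}\to\mathbb T$ is $CG^2$-Lipschitz. So its degree $k'\in\mathbb Z^{d-1}$ satisfies $|k'|\le CG^2$.

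Since $As$ is a section over the translated annulus,
$$\partial_{y_1}\int\ln\mu\,dx_1=\beta(z'+\alpha')-\beta(z')\pmod1 .$$
The left side is a continuous real function of $z'$. Lift $\beta$ to $\langle k',x'\rangle$ plus a periodic function, and integrate over $x'$. This gives $\partial_{y_1}L\in\mathbb Z+\langle k',\alpha'\rangle$. ∎

**Proof of Proposition 3.2.** Choose $0<t<t'<1$ with $Y\subset tK_{E_0}$, and put $Y_j=(t+(t'-t)/j)K_{E_0}$. The distance from $Y_{j+1}$ to the complement of $Y_j$ is at least $cj^{-2}$. By Proposition 3.1 there is $C_*\ge1$ such that, at $E=E_0$,
$$\Phi_{2^j}<C_*j^q\quad\text{on }Y_j\tag{3.1}$$
for all $j\ge1$. Given $j_0$, the inequalities with $j\le j_0$ persist for $E$ near $E_0$.

We show that if $E\in\Sigma$ and $j_0$ is large, independently of $E$, then (3.1) holds for all $j$. This implies $Y\subset K_E$. Assume (3.1) up to some $j\ge j_0$, and put $m=2^j$.

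*Claim. Let $y\in Y_{j+1}$, and let $n$ be a power of two with $m\le n\le j^{q+2}m$. Suppose that*
$$\Phi_{2n}(y)\ge\Phi_n(y)+j.\tag{3.2}$$
*Then the cocycle is uniformly hyperbolic on $\mathbb T_y$, $L(E,y)\ge1/n$, and $\nabla_yL(E,y)=0$.*

To prove the claim, apply Lemma 2.1 with $S=j^{2q+3}$ to $A_p$, for $p\in\{n,2n,-n\}$. For $0\le l\le S^{3b}$, (3.1) and the binary expansion give $\Phi_l(y)\le C(\ln j)^{q+1}$. We also have the identity
$$A_p(z+l\alpha)=A_l(z+p\alpha)A_p(z)A_l(z)^{-1}.$$
With $M=e^{\sqrt j}$, it follows that $\|A_p\|\ge|A_p|_y/M$ on $\mathbb T_y$. Hence, on the tube over $\mathbb B(y,M^{-3})$,
$$\frac{|A_p|_y}{2M}\le\|A_p\|\le e|A_p|_y,\qquad\|\nabla A_p\|\le M|A_p|_y .$$
By (3.2), Lemma 5.2 applies with $a=j/2$ to consecutive blocks $A_n$ along every orbit in this tube. This gives uniform hyperbolicity and $L(E,y)\ge1/n$.

Lemma 5.2 also shows that $\|A_{-n}(z)A_{Nn}(z-Nn\alpha)\|\le\|A_{Nn}(z-Nn\alpha)\|$ for $N\ge2$. Letting $N\to\infty$, we see that a unit vector in the unstable direction satisfies $\|A_{-n}(z)v(z)\|\le1$.

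Next, (3.2) and $\Phi_{2n}\le2\Phi_n$ give $|A_{-n}|_y\ge e^j$. So for $z\in\mathbb T_y$ and $|z'-z|\le M^{-3}/7$,
$$\|A_{-n}(z)v(z')\|\le1+M^{-2}|A_{-n}|_y\le\tfrac1{100}\|A_{-n}(z)\|.$$
Thus $v$ maps this complex ball into a small disc about the most contracted direction of $A_{-n}(z)$. Cauchy's estimate gives $\|\nabla v\|\le CM^3$ on $\mathbb T_y$. By Lemma 3.3 and the Diophantine condition, a nonzero partial derivative of $L$ at $y$ has modulus at least $cM^{-6\tau}$.

On the other hand, $0\le L\le C_*j^q/m$ on $Y_j$. By convexity, $|\nabla_yL(E,y)|\le Cj^{q+2}2^{-j}$. So the gradient vanishes, and the claim is proved.

Now suppose that (3.2) holds with $n=m$ at some $y\in Y_{j+1}$. By the claim, $y$ minimizes the convex function $L(E,\cdot)$, so $L(E,0)\ge1/m$. Choose a power of two $N\in(j^{q+2}/2,j^{q+2}]$. Then $\Phi_{Nm}(0)\ge N$, while $\Phi_m(0)<C_*j^q$. There are $O(\ln j)$ doublings between $m$ and $Nm$, so (3.2) holds at $y=0$ for one of them. The claim then contradicts $E\in\Sigma$.

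Therefore $\Phi_{2m}<C_*j^q+j\le C_*(j+1)^q$ on $Y_{j+1}$. This completes the induction. ∎

## 4. Exact decay rates

Write $\|u\|_y=(\sum_n|u_n|^2e^{2\langle n,y\rangle})^{1/2}$. We deduce the results of Section 1 from four conditions, which we verify afterwards.

1. *(Continuation.)* Every Bloch wave of phase $\theta\in\Theta$ extends holomorphically to the tube over $\operatorname{int}K_E$.
2. *(Lower bound.)* For $u$ as in Theorem 1.1 and $\eta\neq0$,
$$\liminf_{R\to\infty}\frac1R\ln\sum_{\langle n,\eta\rangle\ge R}|u_n|\ge-r_E(\eta).$$
3. *(Existence.)* If $E\in\Sigma_{\rm loc}$ and $\rho(E)\in\Theta$, there is an analytic map $B:\mathbb T^d\to SL(2,\mathbb R)$, homotopic to a constant, with $B(x+\alpha)^{-1}A(x)B(x)=\mathcal R_{\rho(E)}$.

Under (3), $U=B\binom1{-i}$ and $U^*$ are Bloch waves of phases $\rho(E)$ and $-\rho(E)$. So if $\theta\in\Theta$ and $E(\theta)\in\Sigma_{\rm loc}$, then $H_\theta$ has a normalized, exponentially decaying eigenfunction $u^\theta$ with eigenvalue $E(\theta)$. By Lemma 2.2 it is unique up to a unimodular factor.

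4. *(Uniformity.)* For $0<r\le1$ and $s,\varepsilon>0$ there is $C$ such that, if $\theta\in\Theta(\gamma,s)$ and $\mathbb B(y,2r)\subset K_{E(\theta)}$, then
$$\max\{\|u^\theta\|_y,\ \|u^\theta\|_y\|u^\theta\|_{-y}\}\le C\gamma^{-1-\varepsilon}.$$

**Proof of Theorem 1.1.** Lemma 2.2 gives $E\in\Sigma_{\rm loc}$. By (1), $\psi$ is bounded over $(1-\varepsilon)K_E$. The estimate $|u_n|\le|\psi|_ye^{-\langle n,y\rangle}$ then gives (1.3). Since $h_E(n)\ge r_E(\eta)\langle n,\eta\rangle$, the upper bound in (1.4) follows.

For the lower bound, split the sum in (2) at $|n|=C'R$ with $C'$ large. Exponential decay gives
$$\sum_{\langle n,\eta\rangle\ge R}|u_n|\le CR^d\max_{\langle n,\eta\rangle\ge R}|u_n|+e^{-2r_E(\eta)R}\tag{4.1}$$
for large $R$. Now apply (2). ∎

**Proof of Corollary 1.1.** Let $\mu=\min_{\|\xi\|=1}h_E(\xi)$. The upper bound in the first statement follows from (1.3). The ball of radius $\mu$ in the dual norm lies in $K_E$, and it touches $\partial K_E$ at some point $\mu\eta$ with $\eta$ of dual norm one. Then $r_E(\eta)=\mu$, and $\langle n,\eta\rangle\ge R$ implies $\|n\|\ge R$. So (1.4) gives the lower bound.

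For the second statement, let $y_0$ be the boundary point, and normalize $h_E(\xi)=\langle\xi,y_0\rangle=1$. Let $n(R)$ maximize $|u_n|$ on $\{\langle n,y_0\rangle\ge R\}$. By (1.4), $\ln|u_{n(R)}|=-R+o(R)$. By (1.3),
$$R\le\langle n(R),y_0\rangle\le h_E(n(R))\le R+o(R).$$
Every limit point $\xi'$ of $n(R)/R$ is therefore an outer normal at $y_0$ with $h_E(\xi')=1$. Hence $\xi'=\xi$. ∎

Next we prove completeness of the eigenfunctions. The averaging argument for almost every phase is due to Jitomirskaya and Kachkovskiy [22]; see also [4]. The passage to every Diophantine phase, through the continuity of the sum $\nu_n$ below, is due to Ge and You [16]. Put $\theta_m=\theta+\langle m,\alpha\rangle$.

**Lemma 4.1.** *Suppose that $K_I$ has nonempty interior, and let $\theta\in\Theta$. The vectors $u^{\theta_m}(\cdot-m)$ with $E(\theta_m)\in I$ are eigenfunctions of $H_\theta$ with distinct eigenvalues. They form an orthonormal basis of the range of $\chi_I(H_\theta)$.*

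*Proof.* They are eigenfunctions by covariance. The eigenvalues are distinct because $\theta_m\ne\pm\theta_{m'}$ for $m\ne m'$.

Fix a continuous function $f$ that is positive on $I$ and zero elsewhere. Set
$$\nu_n(\theta)=\sum_{m:\,E(\theta_m)\in I}f(E(\theta_m))\,|u^{\theta_m}_{n-m}|^2,\qquad\mu_n(\theta)=\langle\delta_n,f(H_\theta)\delta_n\rangle .$$
Then $\nu_n\le\mu_n$. It suffices to prove equality for all $n$, since a nonnegative operator with zero diagonal is zero.

By (4), for $\theta\in\Theta(\gamma,s)$ with $E(\theta)\in I$ we have $|u_n^\theta|\le C\gamma^{-2}e^{-c|n|}$. This bound gives compactness in $\ell^2$. Together with uniqueness, it shows that $|u^\theta_n|$ is continuous on this set of phases.

If $\theta\in\Theta(\gamma,s)$, then $\theta_m\in\Theta(\gamma(1+2|m|)^{-s},s)$. So the series defining $\nu_n$ converges uniformly, and $\nu_n$ is continuous on each $\Theta(\gamma,s)$.

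By normalization and (2.2), both $\nu_n$ and $\mu_n$ have integral $\int f\,d\mathcal N$. Hence they agree almost everywhere.

Finally, fix $\theta\in\Theta(\gamma,s)$ and put $\Theta'=\Theta(\gamma/2,s+d+1)$. A phase within $\delta$ of $\theta$ can violate the $k$-th inequality defining $\Theta'$ only if $1+|k|\ge c\delta^{-1/s}$. The set of such phases has measure $O(\delta^{1+1/s})$. Thus $\theta$ is a limit of phases in $\Theta'$ at which $\nu_n=\mu_n$. Continuity on $\Theta'$ gives $\nu_n(\theta)=\mu_n(\theta)$. ∎

**Proof of Theorem 1.2.** Since $Z$ is compact, $K_E$ is upper semicontinuous in $E$. Proposition 3.2 gives the openness of $\Sigma_{\rm loc}$ and lower semicontinuity on it. So the inradius of $K_E$ is continuous on $\Sigma_{\rm loc}$. It tends to $0$ at every other point of $\Sigma$, by upper semicontinuity.

By Proposition 3.2, $\Sigma_{\rm loc}$ is covered by countably many intervals $I$ for which $K_I$ has interior. Lemma 4.1 gives localization on each of them. ∎

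**Proof of Theorem 1.3.** Suppose first that $K_I$ has interior. Let $X=\{\theta\in\Theta:E(\theta)\in I\}$. Lemma 4.1, a change of variables and the Cauchy–Schwarz inequality give
$$\mathcal C_I(n)\le\int_X\sum_m|u^\theta_{n+m}||u^\theta_m|\,d\theta\le e^{-\langle n,y\rangle}\int_X\|u^\theta\|_y\|u^\theta\|_{-y}\,d\theta .$$
Let $y\in(1-\varepsilon)K_I$ and $y'=y/(1-\varepsilon/2)$. Hölder's inequality gives $\|u^\theta\|_{\pm y}\le\|u^\theta\|_{\pm y'}^{1-\varepsilon/2}$.

Let $\gamma(\theta)$ be the largest $\gamma$ with $\theta\in\Theta(\gamma,d+1)$. Then $|\{\gamma(\theta)<t\}|\le Ct$. Apply (4) at $y'$, with $\varepsilon/2$ in place of $\varepsilon$. The last integrand is then at most $C_\varepsilon\gamma(\theta)^{-1+\varepsilon^2/4}$, which is integrable. Optimizing over $y$ gives $\mathcal C_I(n)\le C_\varepsilon e^{-(1-\varepsilon)h_I(n)}$.

For the lower bound, let $t>r_I(\eta)$. Some $E\in\Sigma\cap I$ has $t\eta\notin K_E$. Since $Z$ is closed, the same holds on a neighbourhood of $E$, which has positive $d\mathcal N$-measure. So there are $m\in\mathbb Z^d$ and a set $X'\subset X$ of positive measure on which $r_{E(\theta)}(\eta)<t$ and $u^\theta_m\ne0$.

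The vector $u^\theta(\cdot+m)$ is an eigenfunction of $H_{\theta_m}$ with a simple eigenvalue. Its spectral projection is a time average of the evolution. Therefore
$$\mathcal C_I(n)\ge\int_{X'}|u^\theta_m||u^\theta_{n+m}|\,d\theta .$$
By (2) and Fatou's lemma, $e^{tR}\sum_{\langle n,\eta\rangle\ge R}\mathcal C_I(n)\to\infty$. As in (4.1), this proves (1.4) for $\mathcal C_I$. The proof of Corollary 1.1 used only (1.3) and (1.4), so it applies too. Its first statement gives (1.5).

Conversely, suppose that $\mathcal C_I(n)\le Ce^{-2c|n|}$. By covariance, for almost every $\theta\in\Theta$ and all $m$,
$$\sup_t|\langle\delta_n,e^{-itH_\theta}\chi_I(H_\theta)\delta_m\rangle|\le C_{\theta,m}e^{-c|n|}.$$
By the RAGE theorem, such an $H_\theta$ has pure point spectrum in $I$. By time averaging, each eigenvalue in $I$ has an eigenfunction that is $O(e^{-c|n|})$. Lemma 2.2 gives $\mathbb B(0,c/2)\subset K_E$ for these eigenvalues. They are dense in $\Sigma\cap I$ and $Z$ is closed, so $\mathbb B(0,c/2)\subset K_I$. In particular, both sides of (1.5) vanish when $K_I$ has no interior. ∎

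It remains to verify (1)–(4).

### 4.1. Verification of condition (1)

Let $\hat U_k$ and $\widehat{U^*}_k$ be the Fourier coefficients of $U$ and $U^*$. They decay exponentially. Fix $k_0$ with $\hat U_{k_0}\ne0$, and let $l_1,l_2$ be the rows of $\mathcal U^{-1}$. Write
$$p_N(t)=\cos^{2N}\pi t=\sum_{|n|\le N}c_ne^{2\pi int}.$$
Then $c_n\ge0$, $\sum c_n=1$, and $p_N(t)\le\exp(-N\|t\|_{\mathbb T}^2)$. Define the entire function
$$F_N(z)=\sum_{|n|\le N}c_ne^{-2\pi in(\theta+\langle k_0,\alpha\rangle)}A_n(z).$$
By (2.4), for real $x$,
$$F_N(x)=\sum_ke^{2\pi i\langle k,x\rangle}\Big[p_N(\langle k-k_0,\alpha\rangle)\hat U_k\,l_1(x)+p_N(\langle k-k_0,\alpha\rangle-2\theta)\widehat{U^*}_k\,l_2(x)\Big].$$
Put $F(x)=e^{2\pi i\langle k_0,x\rangle}\hat U_{k_0}l_1(x)$. Since $\alpha$ and $\theta$ are Diophantine,
$$|F_N-F|_0\le C\sum_k\exp\big(-cN(1+|k|)^{-C}-c|k|\big)\le C\exp(-N^c).$$

Fix $t<1$. Proposition 3.1 gives $|F_N|_y\le\exp(C\ln^qN)$ for $y\in tK_E$. By convexity, for $y\in t^2K_E$,
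$$\ln|F_{2N}-F_N|_y\le-(1-t)N^c+C\ln^qN .$$
Hence $F_{2^j}$ converges locally uniformly on the tube over $\operatorname{int}K_E$. So $F$ extends to this tube, and so does $l_1$. The entries of $l_1$ are nonzero constant multiples of the entries of $U^*$. Since $K_E$ is symmetric, $U$ extends too. ∎

### 4.2. Verification of condition (2)

Put $r=r_E(\eta)$ and $T(R)=\sum_{\langle n,\eta\rangle\ge R}|u_n|$. Suppose that for some $0<\varepsilon<r$ there are arbitrarily large $R$ with
$$T(R)\le e^{-(r+5\varepsilon)R}.\tag{4.2}$$
Let $u^R$ be the restriction of $u$ to $\{\langle n,\eta\rangle<R\}$, and define $\psi_R,U_R$ from $u^R$ by (2.3). By (1), these functions are holomorphic over $\operatorname{int}K_E+[0,\infty)\eta$.

Put $y=(r+\varepsilon)\eta$, so that $L(E,y)>0$. Again by (1),
$$|\psi_R|_y\le e^{2\varepsilon R}\sum_n|u_n|e^{(r-\varepsilon)\langle n,\eta\rangle}\le Ce^{2\varepsilon R}.\tag{4.3}$$
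The sequence $(H_\theta-E)u^R=-(H_\theta-E)(u-u^R)$ is supported in $\{\langle n,\eta\rangle\le R+C\}$, and its $\ell^1$ norm is at most $CT(R)$. So (4.2) gives
$$|AU_R-e^{2\pi i\theta}U_R(\cdot+\alpha)|_y\le Ce^{-4\varepsilon R}.\tag{4.4}$$

By Oseledets' theorem, for almost every $z\in\mathbb T_y$ there are independent vectors $s^+$ and $s^-$ such that $s_j^\pm=A_j(z)s^\pm$ decays exponentially as $j\to\pm\infty$. Consider the bounded sequence $X_j=e^{2\pi ij\theta}U_R(z+j\alpha)$. We have
$$\det(X_{j+1},s^\pm_{j+1})-\det(X_j,s_j^\pm)=\det\big(X_{j+1}-A(z+j\alpha)X_j,\ s^\pm_{j+1}\big).$$
Sum this over $j\ge0$ for the sign $+$, and over $j<0$ for the sign $-$. By (4.4), both $\det(X_0,s^+)$ and $\det(X_0,s^-)$ are $O(e^{-4\varepsilon R})$. Thus
$$\|U_R(z)\|\le\Gamma(z)e^{-4\varepsilon R},\tag{4.5}$$
where $\Gamma$ is measurable, finite almost everywhere, and independent of $R$.

Write $U=(U_1,U_2)^T$. On $\mathbb T^d$, the difference $|U_1+iU_2|^2-|U_1-iU_2|^2$ equals $-2i\det\mathcal U$, a nonzero constant. So one of the functions $U_1\pm iU_2$, call it $f$, has no real zeros. Let $f_R$ be the same combination of the entries of $U_R$, and put
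$$m_R(t)=\int_{\mathbb T_{t\eta}}\ln|f_R|,\qquad t\ge0 .$$
On a thin tube about $\mathbb T^d$, $f$ has no zeros and $f_R\to f$ uniformly. Hence $m_R(0)$ and $m_R(t_0)$ stay bounded for some small fixed $t_0>0$. Since $m_R$ is convex, $m_R(r+\varepsilon)\ge-C$.

On the other hand, $\Gamma$ is bounded on some subset of $\mathbb T_y$ of measure $\frac12$. Use (4.5) on this set and (4.3) on its complement. This gives
$$m_R(r+\varepsilon)\le\tfrac12(-4\varepsilon R)+\tfrac12(2\varepsilon R)+C=-\varepsilon R+C.$$
For large $R$ the two bounds contradict each other. ∎

### 4.3. Verification of condition (3)

We conjugate the cocycle close to a rotation by means of an almost invariant metric, and then apply KAM theory. For one frequency, almost reducibility of subcritical cocycles is Avila's theorem [3], and its relation to invariant metrics is studied in [28].

By Proposition 3.1, $\Phi_n(y)\le C\ln^q(|n|+2)$ for $y$ in a fixed ball about $0$. For large $N$ put
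$$Q(z)=\sum_{n\in\mathbb Z}e^{-|n|/N}A_n(z)^TA_n(z).$$
Then $\ln|Q|_y\le C\ln^qN$ on that ball. For real $x$ and $j\ge0$, we have $Q(x)\ge\mathrm{Id}$ and
$$e^{-j/N}Q(x)\le A_j(x)^TQ(x+j\alpha)A_j(x)\le e^{j/N}Q(x).\tag{4.6}$$
Call a strip $|\operatorname{Im}z|<w_N$ *admissible* if $w_N=N^{-o(1)}$ as $N\to\infty$. We shrink such a strip finitely many times below.

Let $f$ be $\operatorname{tr}Q$ or $\det Q$, and apply Lemma 2.1 with $S=\ln^{q+1}N$. For $0\le j\le S^{3b}$, (4.6) gives
$$f(x+j\alpha)\le e^{2j/N+2\Phi_j(0)}f(x)\le N^{o(1)}f(x).$$
So $\inf_{\mathbb T^d}f\ge N^{-o(1)}|f|_0$. By the gradient bound, $|f(z)/f(\operatorname{Re}z)-1|\le\frac1{10}$ on an admissible strip. On this strip define
$$D=\sqrt{\det Q},\qquad G=\frac{Q+D\cdot\mathrm{Id}}{\sqrt{D(\operatorname{tr}Q+2D)}},\qquad\tilde A(z)=G(z+\alpha)A(z)G(z)^{-1}.$$
Then $G$ is holomorphic, $\det G=1$, $G^2=Q/D$, and $\ln\|G\|\le C\ln^qN$. On $\mathbb T^d$ it is positive definite, and hence homotopic to a constant.

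By (4.6), the eigenvalues of $\tilde A^T\tilde A$ have ratio at most $e^{2/N}$ on $\mathbb T^d$. Write $\tilde A=p_1\mathrm{Id}+p_2\mathcal R_{1/4}+F$, with $F$ symmetric and traceless. Then $|F|_0\le C/N$ and $|\tilde A|_0\le2$. Divide the width of the strip by $\ln^{q+1}N$. By convexity, $\|F\|\le C/N$ and $\|\tilde A\|\le C$ on the resulting admissible strip.

Now $p_1^2+p_2^2=1-\det F$, and $\tilde A$ is homotopic to a constant. So $\tilde A=\mathcal R_\phi+O(1/N)$ for a periodic holomorphic function $\phi$, which is real on $\mathbb T^d$ and has bounded imaginary part. On half of the strip, $\|\nabla\phi\|\le N^{o(1)}$. Solve
$$\chi(z+\alpha)-\chi(z)=\phi(z)-\bar\phi,\qquad\bar\phi=\int_{\mathbb T^d}\phi,$$
by Fourier series. The Diophantine condition gives $\|\nabla\chi\|\le N^{o(1)}$ on a quarter of the strip. Since $\chi$ is real on $\mathbb T^d$, the matrix $\mathcal R_\chi$ is bounded on an admissible strip.

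Thus $G^{-1}\mathcal R_\chi$ conjugates $A$ to $\mathcal R_{\bar\phi}+O(1/N)$ on a strip of width $N^{-o(1)}$, and it preserves the rotation number. For large $N$, Theorem 5.1 conjugates this cocycle to a constant with rotation number $\rho(E)\notin\frac12\mathbb Z$. Such a constant is conjugate in $SL(2,\mathbb R)$ to $\mathcal R_{\rho(E)}$. ∎

### 4.4. Verification of condition (4)

We may assume that $\theta=\rho(E)$, since $|u^{-\theta}_n|=|u^\theta_{-n}|$ and $K_E$ is symmetric. Denote the given point by $y_0$, and let $U=B\binom1{-i}$. By (1), $U$ and $U^*$ are holomorphic over $\operatorname{int}K_E$. Also $|\det(U,U^*)|=2$, and $\|U\|^2\ge2$ on $\mathbb T^d$. In particular $\|\psi\|_{L^2(\mathbb T^d)}\ge1$, so $\|u^\theta\|_y\le|U|_y$.

The function $f=U_1+iU_2=(B_{11}+B_{22})+i(B_{21}-B_{12})$ satisfies $|f|\ge2$ on $\mathbb T^d$. Its argument is the angle of the rotation in the polar decomposition of $B$, so it has degree zero. Hence the convex function $\int_{\mathbb T_y}\ln|f|$ is constant near $0$, and it is at least $\ln2$ everywhere. It follows that $|U|_y\ge1$ for all $y\in\operatorname{int}K_E$. Put
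$$\Psi(y)=\ln|U|_y+\ln|U^*|_y=\ln|U|_y+\ln|U|_{-y}.$$
Both terms are nonnegative. So it suffices to prove that $\Psi(y_0)\le(1+\varepsilon)\ln(1/\gamma)+C$, and we may assume that $\Psi(y_0)$ is large.

Let $\omega(y)=1-|y-y_0|/r$, and let $y$ maximize $\omega\Psi$ on $\mathbb B(y_0,r)$. Put $P=\Psi(y)$. Then $P\ge\omega(y)P\ge\Psi(y_0)\ge1$. On $\mathbb B(y,r/(2P))$ we have $\omega\ge\omega(y)/2$, and hence $\Psi\le2P$.

Thus Lemma 2.1 applies to $U$ and $U^*$ with $S=2P/r$. Also $\|U(z+j\alpha)\|\le e^{\Phi_j(y)}\|U(z)\|$, and Proposition 3.1 applies at $y$ because $\mathbb B(y,r)\subset K_E$. We obtain, on $\mathbb T_y$,
$$\|U\|\ge|U|_y/M,\qquad\|\nabla U\|\le M|U|_y,\qquad\text{where }M=\exp(C\ln^qP).$$
The same bounds hold for $U^*$.

On $\mathbb T_y$ put $a=U/\|U\|$, $a^*=U^*/\|U^*\|$, and $g=\langle a,a^*\rangle$. Then
$$\|a-ga^*\|=|\det(a,a^*)|\le\delta:=2M^2e^{-P}.$$
Since $P$ is large, $|g|\ge\frac12$. Also $\|\nabla g\|\le CM^2$.

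Apply $A(z)$ to $a-ga^*$, and take the inner product with $a^*(z+\alpha)$. This gives
$$\mu(z)e^{4\pi i\theta}g(z+\alpha)=\mu^*(z)g(z)+O(\delta),$$
where $\mu=\|Aa\|$ and $\mu^*=\|Aa^*\|$ lie in $[C^{-1},C]$.

Write $g/|g|=\exp2\pi i(\langle k,x\rangle+\chi(x))$, with $\chi$ real and periodic. Then $|k|\le CM^2$. The function $\chi(x+\alpha)-\chi(x)$ has mean zero, so it vanishes somewhere. Comparing arguments at that point, we get
$$\gamma(1+CM^2)^{-s}\le\|2\theta+\langle k,\alpha\rangle\|_{\mathbb T}\le CM^2e^{-P}.$$
So $P\le\ln(1/\gamma)+C\ln^qP$. Therefore $\Psi(y_0)\le P\le(1+\varepsilon)\ln(1/\gamma)+C$. ∎

## 5. Appendix

We record three known results used above. The first is the reducibility theorem of Dinaburg and Sinai [11] and Eliasson [13], in the quantitative form stated in [16, Theorem 5.1].

**Theorem 5.1.** *Let $\alpha$ be Diophantine and $\rho\in\Theta$. There are $c,C>0$ with the following property. Let $0<w\le1$, and let $\tilde A:\mathbb T^d\to SL(2,\mathbb R)$ extend holomorphically to $|\operatorname{Im}z|<w$. Suppose that $\|\tilde A-\mathcal R_t\|\le cw^C$ on this strip for some $t\in\mathbb R$, and that $(\alpha,\tilde A)$ has rotation number $\rho$. Then $\tilde A$ is conjugate to a constant by an analytic $SL(2,\mathbb R)$-valued map close to the identity.*

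The second is Cartan's estimate. For $d=1$, see [26, Lecture 11]. The general case follows by restricting to the complex lines $z_0+\mathbb C\xi$ with $\xi\in\mathbb R^d$, and integrating in polar coordinates.

**Lemma 5.1.** *Let $f$ be holomorphic near the closed ball of radius $6\delta$ about $z_0\in\mathbb C^d$. Suppose that $f(z_0)\neq0$ and that $|f|\le e^\Lambda|f(z_0)|$ on this ball. Then for $T\ge1$,*
$$\big|\{x\in\mathbb R^d:\ |x|\le\delta,\ |f(z_0+x)|<e^{-T\Lambda}|f(z_0)|\}\big|\le C_d\,\delta^de^{-cT}.$$

The third is a one-sided avalanche principle. It is the local-to-global lemma for hyperbolic spaces, due to Gromov and Delzant [30].

**Lemma 5.2.** *There is an absolute constant $c_0$ with the following property. Let $a>0$ and $N\ge2$. Suppose that $g_1,\dots,g_N\in SL(2,\mathbb C)$ satisfy*
$$\ln\|g_{j+1}g_j\|\ge\max\{\ln\|g_j\|,\ln\|g_{j+1}\|\}+a+c_0,\qquad1\le j<N.$$
*Then $\|g_N\cdots g_1\|\ge e^a\|g_{N-1}\cdots g_1\|$ and $\|g_N\cdots g_1\|\ge e^{(N-1)a}$.*

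*Proof.* Scale the metric of hyperbolic three-space so that $\operatorname{dist}(o,go)=\ln\|g\|$. Put $x_0=o$, $x_j=(g_j\cdots g_1)^{-1}o$, and $d_{j,l}=\operatorname{dist}(x_j,x_l)$. Gromov's four-point inequality reads
$$d_{0,j}+d_{j-1,j+1}\le\max\{d_{0,j+1}+d_{j-1,j},\ d_{0,j-1}+d_{j,j+1}\}+c_0 .$$
Assume that $d_{0,j}\ge d_{0,j-1}$, which is true for $j=1$. By the hypothesis, the left side exceeds $d_{0,j-1}+d_{j,j+1}+c_0$. So the maximum is attained by its first entry, and the hypothesis then gives $d_{0,j+1}\ge d_{0,j}+a$. Induction on $j$ completes the proof. ∎
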